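\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\title{Local equivalence of real algebraic CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\vnorm}[1]{\left\| #1 \right\|}
\newcommand{\dop}[1]{\frac{\partial}{\partial #1}}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{exa}{Example}
\newtheorem{rem}{Remark}

\begin{document}
\begin{abstract}
We construct two germs of real algebraic CR submanifolds of $\C^{21}$ which
are biholomorphically but not algebraically equivalent, and two which are
formally but not biholomorphically equivalent. We also prove that no algorithm
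decides whether two germs of real algebraic CR submanifolds defined over $\Q$
are biholomorphically equivalent. These results come from one construction,
which turns any linear system of partial differential equations with polynomial
coefficients into an equivalence problem.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Let $M\subset\C^N$ be a real algebraic submanifold through the origin, so that
near $0$
\[ M=\left\{ Z\in\C^N \colon \rho(Z,\bar Z)=0 \right\} \]
for a vector $\rho$ of real valued polynomials with independent differentials.
Let $M'=\{\rho'=0\}$ be another one, of the same dimension. A {\em formal
equivalence} from $(M,0)$ to $(M',0)$ is an invertible formal map $H$ with
$H(0)=0$ such that the components of $\rho'(H(Z),\bar H(\zeta))$ lie in the ideal
of $\C[[Z,\zeta]]$ generated by those of $\rho(Z,\zeta)$. It is {\em biholomorphic}
if it converges, and {\em algebraic} if in addition its components are algebraic
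over $\C(Z)$.

By a classical theorem of Webster \cite{We}, every biholomorphic equivalence of
Levi-nondegenerate real algebraic hypersurfaces in $\C^N$, $N\geq2$, is algebraic.
Baouendi, Ebenfelt and Rothschild \cite{BERacta} extended this to connected,
holomorphically nondegenerate generic submanifolds which are minimal somewhere.
In general a given equivalence need not be algebraic, or even convergent, as
$\R\subset\C$ shows. One therefore asks whether it can be replaced by a better
one: {\em Are biholomorphically equivalent germs of real algebraic CR
submanifolds algebraically equivalent? Are formally equivalent ones
biholomorphically equivalent?} For the background of these questions, see the
surveys \cite{BERbull} and \cite{Mirsurvey}.

Both answers are affirmative at points in general position, by work of Baouendi,
Rothschild and Zaitsev \cite{BRZ1,BRZ2}. They are affirmative at minimal points
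by work of Baouendi, Mir and Rothschild \cite{BMR}, who also settled the first
question for all hypersurfaces. Following a result of Lamel and Mir \cite{LM},
Mir \cite{Mir} answered the first question affirmatively whenever the CR orbits
of $M$ have constant dimension. He showed that holomorphic maps from such an $M$
into real algebraic sets can be approximated to any order by algebraic ones.

The negative results known to us concern manifolds which are not CR, or not
algebraic. At complex tangents of real surfaces in $\C^2$, formal equivalence does
not imply biholomorphic equivalence (Moser and Webster \cite{MW}), and algebraic
approximation can fail (Rond \cite{Rond}). Kossovskiy and Shafikov \cite{KS} used
singular differential equations to construct real-analytic hypersurfaces which
are formally but not biholomorphically equivalent. For real algebraic CR
submanifolds both questions have, to our knowledge, remained open. We answer both
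in the negative.

\begin{thm}\label{t:main}
For each of the following statements there are real algebraic generic submanifolds
$M,M'\subset\C^{21}$ through $0$, defined over $\Q$, of CR dimension one and with
nowhere vanishing Levi form, for which it holds.
\begin{enumerate}
\item[(a)] The germs $(M,0)$ and $(M',0)$ are biholomorphically equivalent, but
not algebraically equivalent.
\item[(b)] The germs $(M,0)$ and $(M',0)$ are formally equivalent, but not
biholomorphically equivalent.
\end{enumerate}
\end{thm}

We have not tried to minimize the dimension. The same construction shows that
Poincar\'e's local equivalence problem has no algorithmic solution, even for
algebraic CR manifolds of fixed dimension and bounded degree. We write
$\N=\{0,1,2,\dots\}$.

\begin{thm}\label{t:undec}
There are an integer $N$ and two families $M_\lambda,M'_\lambda\subset\C^N$ of real
algebraic generic submanifolds through $0$, of CR dimension one and defined by
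polynomials in $\Q[\lambda,\real Z,\imag Z]$, such that
\[ \left\{\lambda\in\N\colon (M_\lambda,0)\text{ and }(M'_\lambda,0)
\text{ are biholomorphically equivalent}\right\} \]
is not recursively enumerable, and hence not decidable. This set does not change
if biholomorphic equivalence is replaced by formal equivalence.
\end{thm}

One step of our proof, Lemma~\ref{l:segre}, uses the method by which Lamel \cite{La}, following \cite{BERpar},
computes the local automorphisms of the Hilbert ball. One writes the sphere as
$\imag w=\vnorm{z}^2$, polarizes the mapping equation, and reads off the map from
its restrictions to the first and second Segre sets. We apply this to manifolds
which are fibered over the sphere, with totally real fibers twisted by a polynomial
flow. The two Segre sets then show that the holomorphic functions which are real on
the manifold are exactly the real invariants of the flow. This reduces our
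equivalence problems to a single linear equation $D\varphi=h$.

The vector field $D$ is modelled on the derivation
$x^3\partial_s+s\partial_t+t\partial_u+x^2\partial_v$, which Daigle and Freudenburg
\cite{DF}, building on work of Roberts \cite{Ro}, showed to be a counterexample to
Hilbert's fourteenth problem. We borrow from these examples the idea of an infinite
sequence of polynomial primitives; compare the cables of Freudenburg and Kuroda
\cite{FK}. What we add is a way of making $D\varphi=h$ express a prescribed system of
differential equations, and a Hilbert space estimate for the primitives which is
strong enough to preserve convergence.

Theorems~\ref{t:main} and \ref{t:undec} will be deduced from the following general
statement. Consider a linear system
\begin{equation}\label{e:pde}
\sum_{i=1}^n A_i(v)\frac{\partial F}{\partial v_i}+B(v)F=c(v)
\end{equation}
for a column $F=(F_1,\dots,F_m)$ of real power series in $v=(v_1,\dots,v_n)$. Here
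$A_i$ and $B$ are $r\times m$ matrices and $c$ is a column of length $r$, all with
entries in $\R[v]$. Choose $\ell\geq1$ so that the entries of the $A_i$ have degree
at most $\ell$ and those of $B$ have degree at most $\ell-1$.

\begin{thm}\label{t:pde}
Let $N=10+2n+m+r+nm(\ell+5)$. There are real algebraic generic submanifolds
$M,M'\subset\C^N$ through $0$, of CR dimension one and with nowhere vanishing Levi
form, with the following properties.
\begin{enumerate}
\item[(i)] $(M,0)$ and $(M',0)$ are formally equivalent if and only if
\eqref{e:pde} has a formal solution.
\item[(ii)] They are biholomorphically equivalent if and only if \eqref{e:pde} has
a convergent solution.
\item[(iii)] If they are algebraically equivalent, then \eqref{e:pde} has a solution
in algebraic power series.
\end{enumerate}
The coefficients of the defining polynomials of $M$ and $M'$ are polynomials over
$\Q$ in the coefficients of $A_i$, $B$ and $c$.
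\end{thm}

We do not assert the converse of (iii). Here are three instances of the theorem.

\begin{exa}\label{x:log}
The formal solutions of $(1+v)F'=1$ are $\log(1+v)+\text{const}$. They converge, and
none of them is algebraic. With $\ell=2$, our construction uses the vector field
\begin{multline*}
X=x^4a\dop{v}+x^5\dop{s_1}+\sum_{\nu=1}^4 s_\nu\dop{s_{\nu+1}}\\
+x^4\bigl(aq-(1+v)b\bigr)\dop{y_1}+\sum_{\nu=1}^6 y_\nu\dop{y_{\nu+1}}
+\mu x^4b\dop{\eta}
\end{multline*}
in the $19$ variables $W=(x,s_1,\dots,s_5,v,a,q,b,y_1,\dots,y_7,\mu,\eta)$. Its flow
$\Phi_t$ is polynomial, and
\[ M=\left\{(z,w,W)\in\C^{21}\colon \imag w=|z|^2,\
\imag\Phi_{-i|z|^4}(W)=0\right\}. \]
The manifold $M'$ is obtained by omitting the last term of $X$.
\end{exa}

\begin{exa}\label{x:euler}
Euler's equation $v^2F'-F=-v$ has exactly one formal solution, the divergent series
$\sum_{k\geq1}(k-1)!\,v^k$. Again we can take $\ell=2$, so that $N=21$.
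\end{exa}

\begin{exa}
Small divisors also occur. For real $\lambda>0$ consider
\[ (1-v_1)(1-v_2)\left(v_1\frac{\partial F}{\partial v_1}
-\lambda v_2\frac{\partial F}{\partial v_2}\right)=v_1v_2. \]
For $j,k\geq1$, the coefficient of $v_1^jv_2^k$ in $F$ has to be
$(j-\lambda k)^{-1}$. So the corresponding germs are formally equivalent exactly when
$\lambda$ is irrational. They are biholomorphically equivalent exactly when there is
an $\varepsilon>0$ with $|j-\lambda k|\geq\varepsilon^{j+k}$ for all $j,k\geq1$.
\end{exa}

\section{Reductions and some preparations}\label{s:prep}

In this section we derive Theorems~\ref{t:main} and \ref{t:undec} from
Theorem~\ref{t:pde}, and then prove three lemmas on which the proof of the latter
rests. By a {\em class} of power series we mean the formal, the convergent, or the
algebraic ones. Each class is closed under sums, products, derivatives and
composition (in particular under setting variables equal to zero), and the implicit
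function theorem holds in each.

\subsection{Reduction to Theorem~\ref{t:pde}}
Theorem~\ref{t:main} is Theorem~\ref{t:pde} applied to Examples~\ref{x:log} and
\ref{x:euler}.

For Theorem~\ref{t:undec} we use a device of Denef and Lipshitz \cite{DL}. Let
$S\subset\N$ be recursively enumerable but not recursive. By the theorem of Davis,
Putnam, Robinson and Matiyasevich (see \cite{Da}), there is a polynomial
$P(\lambda,\alpha)=\sum_{|\gamma|\leq g}P_\gamma(\lambda)\alpha^\gamma$ with integer
coefficients such that $\lambda\in\N$ belongs to $S$ if and only if
$P(\lambda,\alpha)=0$ for some $\alpha\in\N^n$. Let $e_i$ be the $i$th unit
multi-index, and consider the system
\[ v_i\frac{\partial F_\gamma}{\partial v_i}=F_{\gamma+e_i}
\quad(|\gamma|<g,\ 1\leq i\leq n),\qquad
\prod_{i=1}^n(1-v_i)\sum_{|\gamma|\leq g}P_\gamma(\lambda)F_\gamma=1 \]
for unknowns $F_\gamma$, $|\gamma|\leq g$. It has the form \eqref{e:pde} with
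$\ell=n+1$, and its coefficients lie in $\mathbb{Z}[\lambda,v]$.

If $F_0=\sum f_\alpha v^\alpha$, the system says that
$F_\gamma=\sum\alpha^\gamma f_\alpha v^\alpha$ and that
$P(\lambda,\alpha)f_\alpha=1$ for all $\alpha\in\N^n$. For $\lambda\in S$ there is
thus no formal solution. For $\lambda\in\N\setminus S$ there is one, and it converges
because $|P(\lambda,\alpha)|\geq1$. Since $\N\setminus S$ is not recursively
enumerable, Theorem~\ref{t:undec} follows.

\subsection{Twisting by a flow}
Call a vector field $X=\sum_{j=1}^d X_j(W)\,\partial/\partial W_j$ on $\C^d$
{\em triangular} if the $X_j$ are real polynomials vanishing at $0$ and, for some
ordering of the variables, each $X_j$ involves only variables preceding $W_j$. Its
flow $\Phi_t(W)$ is found by integrating polynomials $d$ times. Hence it is a real
polynomial map in $(t,W)$, whose coefficients are polynomials over $\Q$ in those
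of $X$. Let
\[ \HH=\left\{(z,w)\in\C^2\colon\imag w=|z|^2\right\} \]
be the unbounded realization of the sphere, and put
\begin{equation}\label{e:MX}
M_X=\left\{(z,w,W)\in\HH\times\C^d\colon\imag\Phi_{-i|z|^4}(W)=0\right\}.
\end{equation}

The map $(z,w,W)\mapsto(z,w,\Phi_{i|z|^4}(W))$ is a real polynomial automorphism of
$\C^{d+2}$ which carries $\HH\times\R^d$ onto $M_X$. So $M_X$ is a real algebraic
submanifold of dimension $d+3$ through $0$. The projection $M_X\to\HH$ is a
submersion whose fibers $\Phi_{i|z|^4}(\R^d)$ are maximally totally real in $\C^d$.
It follows that $M_X$ is generic of CR dimension one, and that its complex tangent
lines project isomorphically onto those of $\HH$. In particular, the component of its
Levi form belonging to the equation $\imag w=|z|^2$ vanishes nowhere.

\begin{rem}
In the coordinates $(z,u,W)\in\C\times\R\times\R^d$, $u=\real w$, given by this
parametrization, the CR structure is spanned by
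$\partial_{\bar z}-iz\partial_u-2iz^2\bar zX$. This field, its conjugate and their
brackets span the same space as $\partial_z,\partial_{\bar z},\partial_u,X$. The CR
orbits therefore have dimension $3$ over the zeros of $X$ and dimension $4$
elsewhere. This jump at the origin is why the theorem of \cite{Mir} does not apply.
\end{rem}

\subsection{Complexification}
Replace $(\bar z,\bar w,\bar W)$ in \eqref{e:MX} by independent variables
$\zeta=(\chi,\tau,\Omega)$. Since $\Phi$ has real coefficients, the complexification
of $M_X$ is given by
\begin{equation}\label{e:cx}
w=\tau+2iz\chi,\qquad W=\Phi_{2iz^2\chi^2}(\Omega).
\end{equation}
We say that a formal series $\Psi(z,w,W)$ is {\em real on $M_X$} if
$\Psi(Z)-\bar\Psi(\zeta)$ vanishes on \eqref{e:cx}, that is, if
\begin{equation}\label{e:real}
\Psi\bigl(z,\tau+2iz\chi,\Phi_{2iz^2\chi^2}(\Omega)\bigr)=\bar\Psi(\chi,\tau,\Omega).
\end{equation}

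\begin{lem}\label{l:segre}
A formal series $\Psi$ is real on $M_X$ if and only if it depends only on $W$, has
real coefficients, and satisfies $X\Psi=0$.
\end{lem}

\begin{proof}
Setting $\chi=0$ in \eqref{e:real} gives
$\Psi(z,\tau,\Omega)=\bar\Psi(0,\tau,\Omega)$. So $\Psi$ does not depend on $z$, and
$\Psi=\bar\Psi$. Now \eqref{e:real} involves $z$ and $\chi$ only through $t=z\chi$,
and reads
\[ \Psi\bigl(\tau+2it,\Phi_{2it^2}(\Omega)\bigr)=\Psi(\tau,\Omega). \]
The coefficient of $t$ gives $\Psi_w=0$, after which the coefficient of $t^2$ gives
$X\Psi=0$. Conversely, $X\Psi=0$ implies $\Psi\circ\Phi_t=\Psi$, which gives
\eqref{e:real} for a real series $\Psi(W)$.
\end{proof}

Now let $D$ be a triangular vector field in variables $\xi$, and let $h(\xi)$ be a
real polynomial. Adjoin two more variables $\mu$ and $\eta$, and consider the
triangular vector fields
\begin{equation}\label{e:XX}
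X=D+\mu h(\xi)\dop{\eta},\qquad X'=D
\end{equation}
in the variables $W=(\xi,\mu,\eta)$.

\begin{lem}\label{l:equiv}
Fix a class of power series. There is an equivalence of this class from $(M_X,0)$ to
$(M_{X'},0)$ if and only if there is a real series $\varphi(\xi)$ of this class with
$D\varphi=h$.
\end{lem}

\begin{proof}
Suppose that $D\varphi=h$; we may assume $\varphi(0)=0$. Put
$G(W)=(\xi,\mu,\eta-\mu\varphi(\xi))$. The flows $\Phi_t$ of $X$ and $\Phi'_t$ of $X'$
have the same $(\xi,\mu)$-components. Moreover $\Phi_t$ preserves $\eta-\mu\varphi$,
and $\Phi'_t$ preserves $\eta$. Hence $G\circ\Phi_t=\Phi'_t\circ G$. As $G$ has real
coefficients, \eqref{e:cx} shows that $(z,w,G(W))$ is an equivalence.

For the converse, let $L$ be the real vector space of differentials $d\Psi(0)$ of
series $\Psi$ of our class which are real on $M_X$. Define $L'$ in the same way for
$M_{X'}$. If $H$ is an equivalence of our class and $\Psi'$ is real on $M_{X'}$, then
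$\Psi'\circ H$ is real on $M_X$. Since $H$ is invertible, $\dim L\geq\dim L'$.

On the other hand, $L\subset L'$. Indeed, let $\Psi(\xi,\mu,\eta)$ be a real series
with $X\Psi=0$. Setting $\mu=0$ in this equation shows that $X'$ annihilates
\[ \Psi(\xi,0,\eta)+\mu\Psi_\mu(0). \]
This series has the same differential at $0$ as $\Psi$, so Lemma~\ref{l:segre} gives
the inclusion.

Thus $L=L'$. Since $d\eta\in L'$, there is a real series $\Psi(\xi,\mu,\eta)$ of our
class with
\begin{equation}\label{e:Psi}
X\Psi=0,\qquad\Psi(0)=0,\qquad d\Psi(0)=d\eta.
\end{equation}
Solve $\Psi=0$ for $\eta=\psi(\xi,\mu)$. On this graph we have
$D\Psi+\Psi_\eta D\psi=0$ by the chain rule, and $D\Psi+\Psi_\eta\,\mu h=0$ by
\eqref{e:Psi}. Because $\Psi_\eta$ is a unit, $D\psi=\mu h$. So
$\varphi(\xi)=\psi_\mu(\xi,0)$ satisfies $D\varphi=h$.
\end{proof}

\subsection{A sequence of primitives}
Fix $\ell\geq1$. In independent variables $x$, $s=(s_1,\dots,s_5)$ and
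$Y=(Y_{-\ell},\dots,Y_{\ell+5})$, consider
\[ E=x^5\dop{s_1}+\sum_{\nu=1}^4s_\nu\dop{s_{\nu+1}}
+\sum_{\nu=-\ell}^{\ell+4}Y_\nu\dop{Y_{\nu+1}}. \]
The next lemma will let us integrate by parts infinitely often with only finitely
many variables.

\begin{lem}\label{l:prim}
There are real polynomials $\beta_k(x,s,Y)$, $k\geq0$, linear in $Y$, and a constant
$C$ such that
\begin{enumerate}
\item[(a)] $E\beta_0=Y_0$ and $E\beta_{k+1}=x^4\beta_k$;
\item[(b)] $\beta_k(\theta x,\theta^5s,Y)=\theta^{4k}\beta_k(x,s,Y)$ for
$\theta\in\C$;
\item[(c)] $|\beta_k|\leq C^{k+1}/k!$ on the closed unit polydisc.
\end{enumerate}
\end{lem}

\begin{proof}
We first recall the representations of $\mathfrak{sl}_2$. By a {\em module} we mean a
finite dimensional real Hilbert space with an operator $E$ such that
$[[E,E^*],E]=2E$. The eigenvalues of $[E,E^*]$ are called weights. Tensor products
and symmetric powers of modules are modules, with $E$ acting by the Leibniz rule.
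Every module is an orthogonal sum of irreducible ones. An irreducible module has an
orthonormal basis $u_0,\dots,u_\Lambda$ in which $u_\nu$ has weight $\Lambda-2\nu$ and
\begin{equation}\label{e:sl2}
Eu_0=0,\qquad Eu_\nu=\sqrt{\nu(\Lambda-\nu+1)}\;u_{\nu-1}
\quad(1\leq\nu\leq\Lambda).
\end{equation}

We need the following consequence. Let $K\geq1$, and let $P=P^{(0)}$ be a vector of
weight $\omega\geq2K-1$ in a module. Then the module contains vectors $P^{(\kappa)}$
of weight $\omega-2\kappa$ with
\begin{equation}\label{e:gain}
EP^{(\kappa)}=P^{(\kappa-1)},\qquad
\|P^{(\kappa)}\|\leq\frac{\vnorm{P}}{\kappa!}\qquad(1\leq\kappa\leq K).
\end{equation}
By orthogonality it suffices to check this in an irreducible module. There $P$ is a
multiple of some $u_\sigma$, and $\Lambda=\omega+2\sigma\geq\sigma+K$. For
$\nu=\sigma+\kappa$ the coefficient in \eqref{e:sl2} is
\[ \sqrt{(\sigma+\kappa)(\omega+\sigma-\kappa+1)}\geq\kappa, \]
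so suitable multiples of the $u_{\sigma+\kappa}$ satisfy \eqref{e:gain}.

Now put $s_0=x^5$. Let $V$ be the real span of $s_0,\dots,s_5$, and $U$ the real span
of the $Y_\nu$. On each of these spaces our vector field $E$ acts as a single Jordan
block. Rescaling the basis vectors brings it to the form \eqref{e:sl2}, with
$\Lambda=5$ and $\Lambda=2\ell+5$ respectively. So $V$ and $U$ become modules in
which $s_\nu$ and $Y_\nu$ have weight $5-2\nu$, and we can arrange that
$\vnorm{s_0}=1$. Give
\[ \mathcal{P}_j=\Sym^jV\otimes U\subset V^{\otimes j}\otimes U \]
the induced inner product. The space of real polynomials in $(x,s,Y)$ which are
linear in $Y$ is
\[ \bigoplus_{j\geq0}\ \bigoplus_{i=0}^4x^i\mathcal{P}_j. \]
The summand $x^i\mathcal{P}_j$ consists of the polynomials which are homogeneous of
degree $i+5j$ under the scaling in (b). We declare the sum orthogonal and set
$\vnorm{x^iP}=\vnorm{P}$ for $P\in\mathcal{P}_j$ and $0\leq i\leq4$.

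Multiplication by $s_0$ is tensoring with a unit vector followed by an orthogonal
projection. Hence multiplication by $x$ does not increase norms. We give $x$ the
weight $1$, which agrees with the weight $5$ of $s_0$.

We now construct $\beta_k$ of degree $4k$ and weight $2k+3$, beginning with
$\beta_0=Y_1$ and $\beta_1=x^4Y_2$. Suppose that $K\geq1$ is a power of two and that
$\beta_0,\dots,\beta_K$ have been found. Write $\beta_K=x^iP$, where $4K=i+5j$,
$0\leq i\leq4$ and $P\in\mathcal{P}_j$. The weight of $P$ is $2K+3-i\geq2K-1$. So we
may apply \eqref{e:gain} and define
\[ \beta_{K+\kappa}=x^{4\kappa+i}P^{(\kappa)},\qquad1\leq\kappa\leq K. \]
These polynomials have the required degree and weight. They satisfy (a) because
$Ex=0$. This proves (a) and (b).

The numbers $n_k=k!\vnorm{\beta_k}$ satisfy
\[ n_{K+\kappa}\leq\binom{K+\kappa}{\kappa}n_K\leq4^Kn_K,\qquad1\leq\kappa\leq K. \]
By induction $n_K\leq4^{K-1}n_1$ when $K$ is a power of two, and therefore
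$n_k\leq16^kn_1$ for all $k\geq1$. Finally, there is a constant $C_0\geq1$ such that
evaluation at any point of the closed unit polydisc has norm at most $C_0$ on the
complexifications of $V$ and $U$. It then has norm at most $C_0^{j+1}$ on
$x^i\mathcal{P}_j$. The summand containing $\beta_k$ has $j\leq k$, and (c) follows.
\end{proof}

\section{Proof of Theorem~\ref{t:pde}}

Besides $v\in\C^n$, we introduce variables $a\in\C^n$, $q\in\C^m$ and $b\in\C^r$, the
last one written as a row. Define
\[ \delta=\sum_{i=1}^na_i\dop{v_i}+\sum_{j=1}^m\bigl(bB(v)\bigr)_j\dop{q_j},
\qquad p_{ij}=a_iq_j-\bigl(bA_i(v)\bigr)_j, \]
where $1\leq i\leq n$ and $1\leq j\leq m$. On functions which do not depend on $q$,
the field $\delta$ acts as $\sum a_i\partial/\partial v_i$. The degree bounds on
$A_i$ and $B$ therefore give
\begin{equation}\label{e:nil}
\delta^{\ell+1}p_{ij}=0.
\end{equation}

Next we adjoin the variables $x$, $s_1,\dots,s_5$ and $y_{ij\nu}$,
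$1\leq\nu\leq\ell+5$. We write $\xi=(x,s,v,a,q,b,y)$ and put
\begin{equation}\label{e:D}
\begin{aligned}
D&=x^4\delta+x^5\dop{s_1}+\sum_{\nu=1}^4s_\nu\dop{s_{\nu+1}}
+\sum_{i,j}\left(x^4p_{ij}\dop{y_{ij1}}
+\sum_{\nu=1}^{\ell+4}y_{ij\nu}\dop{y_{ij,\nu+1}}\right),\\
h&=x^4\,b\,c(v).
\end{aligned}
\end{equation}
The field $D$ is triangular for the ordering $x,a,b,v,q,s,y$. Let $X$ and $X'$ be
given by \eqref{e:XX}, and set $M=M_X$ and $M'=M_{X'}$.

There are $6+2n+m+r+nm(\ell+5)$ variables in $\xi$. Together with $z,w,\mu,\eta$
this gives the stated value of $N$. The geometric properties of $M$ and $M'$, and the
statement about their coefficients, follow from Section~\ref{s:prep}. By
Lemma~\ref{l:equiv}, it remains to compare the equation $D\varphi=h$ with
\eqref{e:pde}.

Suppose first that $\varphi$ is a real series, of any of the three classes, with
$D\varphi=h$. In this equation we set $s=0$ and $y=0$, divide by $x^4$, and then set
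$x=0$. The result is
\begin{equation}\label{e:restr}
\delta\varphi_0+\sum_{i,j}p_{ij}\,g_{ij}=b\,c(v),
\end{equation}
where $\varphi_0$ and $g_{ij}$ are the restrictions of $\varphi$ and
$\partial\varphi/\partial y_{ij1}$ to $\{x=0,\ s=0,\ y=0\}$. Regard these as power
series in $(a,q,b)$ with coefficients depending on $v$. Let $F_j(v)$ be the
coefficient of $q_j$ in $\varphi_0$, and let $g^0_{ij}(v)$ be the constant term of
$g_{ij}$. The coefficient of the monomial $a_iq_j$ in \eqref{e:restr} gives
\[ \frac{\partial F_j}{\partial v_i}+g^0_{ij}=0. \]
The coefficient of the monomial $b_k$ gives
\[ \sum_jB_{kj}F_j-\sum_{i,j}(A_i)_{kj}\,g^0_{ij}=c_k. \]
So $F$ solves \eqref{e:pde}, and it belongs to the same class as $\varphi$. This
proves (iii) and the ``only if'' parts of (i) and (ii).

For the converse, fix $i$ and $j$, and make the substitution
\[ Y_\nu=y_{ij\nu}\quad(1\leq\nu\leq\ell+5),\qquad
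Y_{-\nu}=x^{4\nu+4}\delta^\nu p_{ij}\quad(0\leq\nu\leq\ell) \]
in the polynomials $\beta_k$ of Lemma~\ref{l:prim}. Call the resulting polynomials
$\beta^{ij}_k(\xi)$. By \eqref{e:nil} and \eqref{e:D}, the substituted expressions
satisfy $DY_{-\ell}=0$ and $DY_{\nu+1}=Y_\nu$. Also, $D$ and $E$ agree on $x$ and $s$.
The substitution thus intertwines $E$ with $D$, and we obtain
\begin{equation}\label{e:chain}
D\beta_0^{ij}=x^4p_{ij},\qquad D\beta_{k+1}^{ij}=x^4\beta_k^{ij}.
\end{equation}

For a real formal series $g(v)$, define
\begin{equation}\label{e:T}
T_{ij}g=\sum_{k=0}^\infty(-1)^k\beta_k^{ij}\,\delta^kg.
\end{equation}
By Lemma~\ref{l:prim}(b), $\beta_k^{ij}$ vanishes at $0$ to order at least $4k/5$, so
$T_{ij}g$ is a well defined real formal series. We have
$D(\delta^kg)=x^4\delta^{k+1}g$. Together with \eqref{e:chain}, this makes the sum for
$D(T_{ij}g)$ telescope:
\begin{equation}\label{e:DT}
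\begin{aligned}
D(T_{ij}g)&=x^4p_{ij}\,g+\sum_{k\geq1}(-1)^kx^4\beta_{k-1}^{ij}\,\delta^kg
+\sum_{k\geq0}(-1)^kx^4\beta_k^{ij}\,\delta^{k+1}g\\
&=x^4p_{ij}\,g.
\end{aligned}
\end{equation}

If $g$ converges, then so does $T_{ij}g$. To see this, note that $\delta^kg$ is the
$k$th derivative of $t\mapsto g(v+ta)$ at $t=0$. Cauchy's estimate on the disc
$|t|\leq1$ gives a constant $C_1$ with $|\delta^kg|\leq C_1k!$ for all $k$, on a fixed
neighbourhood of $(v,a)=0$. Choose $\theta>0$ with $C\theta^4\leq1/2$. For complex
$\xi$ near $0$ we have $|x|\leq\theta$ and $|s_\nu|\leq\theta^5$, and the substituted
values of the $Y_\nu$ have modulus at most $1$. There, parts (b) and (c) of
Lemma~\ref{l:prim} give
\[ \bigl|\beta_k^{ij}\,\delta^kg\bigr|\leq
\theta^{4k}\,\frac{C^{k+1}}{k!}\,C_1k!\leq CC_1\,2^{-k}. \]
Hence \eqref{e:T} converges uniformly near $0$, to a holomorphic function whose Taylor
series is $T_{ij}g$.

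Now let $F$ be a formal solution of \eqref{e:pde}, and put
\begin{equation}\label{e:phi}
\varphi=\sum_jq_jF_j-\sum_{i,j}T_{ij}\frac{\partial F_j}{\partial v_i}.
\end{equation}
The definitions of $\delta$ and $p_{ij}$ give
\[ \delta\sum_jq_jF_j=\sum_{i,j}p_{ij}\frac{\partial F_j}{\partial v_i}
+b\left(\sum_iA_i\frac{\partial F}{\partial v_i}+BF\right)
=\sum_{i,j}p_{ij}\frac{\partial F_j}{\partial v_i}+b\,c. \]
By \eqref{e:DT}, it follows that $D\varphi=x^4b\,c=h$. If $F$ converges, then
$\varphi$ converges as well. By Lemma~\ref{l:equiv} and its proof,
\[ H(z,w,\xi,\mu,\eta)=\bigl(z,w,\xi,\mu,\eta-\mu\varphi(\xi)\bigr) \]
is a formal equivalence from $(M,0)$ to $(M',0)$, and it is biholomorphic when $F$
converges. This proves the remaining parts of (i) and (ii). \qed

\begin{rem}
The proof also shows that the approximation theorem of \cite{Mir} fails without its
hypothesis on the CR orbits, already for $1$-jets and for the target $\R\subset\C$. In
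Example~\ref{x:log}, the holomorphic function $\eta-\mu\varphi$ maps $(M,0)$ into $\R$.
An algebraic function mapping $(M,0)$ into $\R$ with the same $1$-jet would satisfy
\eqref{e:Psi}, and would thus produce an algebraic solution of $(1+v)F'=1$. In the same
way, Example~\ref{x:euler} gives a formal map from $(M,0)$ into $\R$ whose $1$-jet is
not that of any convergent one.
\end{rem}

\end{document}
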